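\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate,1]{label=(\arabic*)}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CK}{\mathcal K}
\newcommand{\CT}{\mathcal T}
\newcommand{\CW}{\mathcal W}
\newcommand{\KT}{\mathfrak T}
\newcommand{\kmin}{\kappa_{\min}}
\newcommand{\Split}{\textsc{Split}}
\newcommand{\contract}{\mathord{\downarrow}}
\newcommand{\uend}{\hfill$\lrcorner$\par\medskip}
\newcommand{\claim}[1]{\par\medskip\noindent\textit{Claim~#1.}\ }
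\newcommand{\cproof}{\par\smallskip\noindent\textit{Proof.}\ }
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}\ }
\renewcommand{\bar}{\overline}
\renewcommand{\tilde}{\widetilde}

\title{Computing Tangles in Single-Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Grohe and Schweitzer showed that the tangles of order at most $k$ of a
connectivity function on an $n$-element set, and a canonical tree
decomposition that distinguishes them, can be computed in time $n^{O(k)}$.
They asked whether these problems are fixed-parameter tractable. We solve both
deterministically in time $2^{O(k)}n^{O(1)}$, for every connectivity function
given by an oracle. In this model, time $2^{o(k)}n^{O(1)}$ is impossible.

As a consequence, a branch decomposition of width at most $k$ can be found in
time $2^{O(k)}n^{O(1)}$ whenever one exists. This improves the recent
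$2^{O(k^2)}n^{O(1)}$ algorithm of Korhonen and Oum, and it applies to the rank
width, carving width and branch width of graphs and to the branch width of
matroids.
\end{abstract}

\section{Introduction}

A tangle locates a highly connected part of a structure without saying which
elements belong to it. All it does is to choose, consistently, one side of
every separation of order less than some number $k$. Robertson and
Seymour~\cite{gm10} invented tangles for their work on graph minors, but the
definition needs nothing more than a symmetric and submodular function
measuring the order of separations. It therefore applies equally to vertex
cuts and edge cuts in graphs, to cut rank, and to matroids.

Two theorems explain why tangles matter. By the first, the largest order of a
tangle equals the branch width~\cite{gm10}. By the second, the tangles are
arranged in a tree~\cite{gm10,ggw09}, and the tree can be chosen so that it is
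invariant under isomorphisms. This canonical version is due to Carmesin,
Diestel, Hamann and Hundertmark~\cite{cdhh16} for graphs and to
Hundertmark~\cite{hun11} in general.

Both theorems have algorithmic counterparts in which the connectivity function
is given by an oracle. Oum and Seymour~\cite{os07} decide in time $n^{O(k)}$
whether the branch width is at most $k$, where $n$ is the size of the ground
set. Grohe and Schweitzer~\cite{gs16} compute, within the same bound, a data
structure for all tangles of order at most $k$ and a canonical tree
decomposition for these tangles. This decomposition underlies their isomorphism
test for graphs of bounded rank width~\cite{gs15}. They asked whether $k$ can
be removed from the exponent of $n$, if only for special functions such as cut
rank.

For branch width, fixed-parameter algorithms were first found in special cases
(see~\cite{ho08,jko21}). The general case was settled recently by Korhonen and
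Oum~\cite{ko26}, with running time $2^{O(k^2)}n^{O(1)}$. As they point out,
this also improved the dependence on $k$ for rank width, carving width and the
branch width of graphs. Their algorithm uses an approximate branch
decomposition to cut the instance into pieces of size $2^{O(k)}$, and runs the
algorithm of Oum and Seymour on each piece. When we ask for all tangles of
order $k$, however, the branch width may be arbitrarily large, and a tangle may
sit in a tiny part of a huge and otherwise well-connected structure. Oum and
Soko\l owski~\cite{os26} describe all separations of order $k$ without any
assumption on the width, but their algorithm takes time $n^{O(k)}$. To our
knowledge, the question of Grohe and Schweitzer has remained open.

We answer it for all connectivity functions. Our first main result is a
deterministic algorithm that builds the tangle data structure in time
$2^{O(k)}n^{O(1)}$ (Theorem~\ref{theo:ds}). Afterwards, each query takes time
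polynomial in $n$ and $k$. Our second main result is that the canonical tree
decomposition can be computed in time $2^{O(k)}n^{O(1)}$ as well
(Theorem~\ref{theo:candec}). By duality, we obtain the same bound for exact
branch width (Theorem~\ref{theo:bw}), which improves the dependence on $k$
in~\cite{ko26}. For all three problems, $2^{\Omega(k)}$ oracle queries are
necessary, even if $n=O(k)$ and randomisation is allowed
(Theorem~\ref{theo:lower}).

We construct the tangles order by order, and represent each of them by
$2^{O(k)}$ small sets. The main difficulty is to get hold of an unknown minimal
member $A$ of an unknown tangle of order $k+1$. It turns out to be enough to
find a subset of $A$ that meets all members of the known tangle of order $k$.
Instead of guessing its elements, which would cost $n^{\Theta(k)}$, we push
flow out of $A$. Here a flow is an integer point of the base polyhedron of the
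connectivity function, and at most $k$ units can leave $A$. We show that at any
time one can compute a few options, one of which pushes more flow out of $A$,
reveals an element of $A$, or shrinks the region that remains to be searched by
a constant factor. Pushing $t$ units costs only $2^{O(t)}$ options, and so the
whole search tree has $2^{O(k)}n^3$ nodes.

Several ingredients come from earlier work. The rank function of a tangle goes
back to~\cite{gm10,ggrw06}. The branching procedure of
Section~\ref{sec:witness} is essentially the one by which Korhonen and
Oum~\cite{ko26} cover a polymatroid with three proper flats. Small certificates
for tangles were studied by Grohe and Schweitzer~\cite{gs15}, and
Seibt~\cite{sei25} proved that single-exponential size suffices. Base polyhedra
are due to Edmonds~\cite{edm70}, and improving a balanced separation until its
boundary is well linked is a familiar device in the theory of width parameters.
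The passage from the data structure to the canonical decomposition is that
of~\cite{gs16}. The new part is the construction of the tangles in
Sections~\ref{sec:flows} and~\ref{sec:ds}.

\section{Connectivity Functions, Tangles, and Witnesses}

We first fix the terminology, following~\cite{gs16}, and collect the known
results that we use. Then we describe how tangles will be represented.

Throughout, $U$ is a set of $n\ge1$ elements. We write $\bar X=U\setminus X$,
$X+v=X\cup\{v\}$ and $[p]=\{1,\dots,p\}$. A function $\kappa\colon2^U\to\NN$ is
a \emph{connectivity function} if $\kappa(\emptyset)=0$,
$\kappa(X)=\kappa(\bar X)$, and
$\kappa(X)+\kappa(Y)\ge\kappa(X\cap Y)+\kappa(X\cup Y)$ for all
$X,Y\subseteq U$. The last property is \emph{submodularity}, and $\kappa(X)$ is
the \emph{order} of $X$.

For disjoint $B,B'\subseteq U$, a \emph{$(B,B')$-separation} is a set $Z$ with
$B\subseteq Z\subseteq\bar{B'}$. The least order of such a set is denoted by
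$\kmin(B,B')$. By submodularity, the $(B,B')$-separations of this order are
closed under union and intersection. The smallest of them is the
\emph{leftmost minimum} $(B,B')$-separation.

\subsection{Tangles and Decompositions}

A \emph{tangle of order $k\ge 0$} is a family $\CT$ of subsets of $U$ of order
less than $k$ such that
\begin{enumerate}[label=(T\arabic*)]
\item\label{t1} if $\kappa(X)<k$, then $X\in\CT$ or $\bar X\in\CT$;
\item\label{t2} any three members of $\CT$, not necessarily distinct, have a
  common element;
\item\label{t3} no member of $\CT$ is a singleton.
\end{enumerate}
The order is regarded as part of the tangle. We will constantly use the
following consequence of \ref{t1} and \ref{t2}:
\begin{equation}\label{eq:up}
  \text{if $X,Y\in\CT$, $X\cap Y\subseteq Z$ and $\kappa(Z)<k$, then $Z\in\CT$.}
\end{equation}
For $j\le k$, the members of $\CT$ of order less than $j$ form a tangle of
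order $j$. It is a \emph{truncation} of $\CT$, and $\CT$ \emph{extends} it. A
\emph{$(\CT,\CT')$-separation} is a set $Z\in\CT$ with $\bar Z\in\CT'$. It is
\emph{minimum} if it has the least possible order. Such separations exist
exactly when neither tangle extends the other.

\begin{fact}[{\cite[Lemma 2.8]{gs16}}]
If there is a $(\CT,\CT')$-separation, then there is a minimum one,
$Z(\CT,\CT')$, that is contained in all minimum ones. It is called the
\emph{leftmost minimum} $(\CT,\CT')$-separation.
\end{fact}

For $n\ge2$, a \emph{branch decomposition} of $\kappa$ is a tree with all
degrees in $\{1,3\}$ whose leaves are the elements of $U$. Each edge splits $U$
into two sets $X,\bar X$, and the \emph{width} is the largest order of a set
$X$ arising in this way. The \emph{branch width} of $\kappa$ is the least
possible width.

\begin{fact}[{Robertson and Seymour \cite{gm10}; see \cite[Section 2.2]{gs16}}]
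\label{fact:rs}
For every $k$, there are at most $n$ tangles of order $k$. If $n\ge2$, then the
branch width of $\kappa$ is at most $k$ if and only if there is no tangle of
order $k+1$.
\end{fact}

A \emph{tree decomposition} of $\kappa$ is a tree $T$ together with disjoint,
possibly empty, sets $\beta(t)$ for $t\in V(T)$ whose union is $U$. For an edge
$st$, let $\tilde\beta(s,t)$ be the union of the sets $\beta(u)$ over the
component of $T-st$ containing $t$. Let $\KT$ be the set of those tangles of
order at most $\ell$ that have no other extension of order at most $\ell$. A
\emph{tree decomposition for the tangles of order at most $\ell$} is a tree
decomposition $(T,\beta)$ with an injection $\tau\colon\KT\to V(T)$ such that
\begin{enumerate}[label=(TD\arabic*),leftmargin=*]
\item\label{td1} for all distinct $\CT,\CT'\in\KT$, the path from $\tau(\CT')$
  to $\tau(\CT)$ traverses an edge $(s,t)$ for which $\tilde\beta(s,t)$ is a
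  minimum $(\CT,\CT')$-separation;
\item\label{td2} every oriented edge of $T$ plays this role for some
  $\CT,\CT'\in\KT$;
\item $\tilde\beta(s,\tau(\CT))\in\CT$ for all $\CT\in\KT$ and all neighbours
  $s$ of $\tau(\CT)$.
\end{enumerate}
A construction of such decompositions is \emph{canonical} if every isomorphism
between two connectivity functions induces an isomorphism between their
decompositions.

\subsection{The Model of Computation}

The input consists of $U$, an oracle for $\kappa$, and an integer $\ell\ge1$
that bounds the orders of all tangles under consideration. An oracle call and
an arithmetic operation each count as one step. \emph{Polynomial time} means
time $(\ell n)^{O(1)}$, and \emph{single-exponential time} means time
$2^{O(\ell)}n^{O(1)}$. All hidden constants are absolute.

\begin{fact}[\cite{iff01,sch00}]\label{fact:sfm}
A minimiser of a submodular function on $2^U$, given by an oracle, can be found
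in $n^{O(1)}$ steps.
\end{fact}

Hence we can also minimise over all sets between two given sets, and, by trying
to exclude each element in turn, find the smallest minimiser. The largest
minimiser is found in the same way. In particular, $\kmin$ and leftmost minimum
$(B,B')$-separations are computable in polynomial time.

\begin{lemma}\label{lem:bounded}
There is a connectivity function $\kappa'$ on $U$, computable in polynomial
time, with $\kappa'(X)\le\ell n$ and
$\min\{\kappa'(X),\ell\}=\min\{\kappa(X),\ell\}$ for all $X\subseteq U$.
\end{lemma}

\begin{proof}
Let $\kappa'(X)=\min_{Y\subseteq U}\big(\kappa(Y)+\ell\,|X\triangle Y|\big)$.
This can be evaluated by Fact~\ref{fact:sfm}, and it is symmetric. It is
submodular because $\kappa$ is and because, as one checks element by element,
\[
|X_1\triangle Y_1|+|X_2\triangle Y_2|\ge
|(X_1\cap X_2)\triangle(Y_1\cap Y_2)|+|(X_1\cup X_2)\triangle(Y_1\cup Y_2)|.
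\]
The choices $Y=\emptyset$ and $Y=X$ give $\kappa'(X)\le\ell|X|$ and
$\kappa'(X)\le\kappa(X)$. If $\kappa'(X)<\ell$, the minimum must be attained at
$Y=X$.
\end{proof}

The two functions have the same tangles of order at most $\ell$, and the same
minimum separations between them. So in Sections~\ref{sec:flows}
and~\ref{sec:ds} we may and do assume that $\kappa(X)\le\ell n$ for all $X$.

\subsection{Rank}

Let $\CT$ be a tangle of order $k$. The \emph{rank} of $B\subseteq U$ is
\[
r(B)=r_\CT(B)=\min\big(\{k\}\cup\{\kappa(X)\mid X\in\CT,\ X\cap B=\emptyset\}\big).
\]
This function is monotone. We call $B$ \emph{spanning} if $r(B)=k$, that is, if
$B$ meets every member of $\CT$. By \ref{t1},
\begin{equation}\label{eq:span}
  \kmin(B,B')\ge k\qquad\text{for all disjoint spanning sets $B,B'$.}
\end{equation}
If $B$ is not spanning, let $H(B)=\{v\in U\mid r(B+v)>r(B)\}$.

\begin{lemma}\label{lem:H}
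Let $B\subseteq B'$ be sets that are not spanning. Then $H(B)\in\CT$ and
$H(B')\subseteq H(B)$.
\end{lemma}

\begin{proof}
For every non-spanning set $C$, choose $X_C$ inclusion-wise minimal among the
members of $\CT$ that are disjoint from $C$ and have order $r(C)$. The set
$X_B\cup X_{B'}$ is disjoint from $B$, and by \eqref{eq:up} it lies in $\CT$ if
its order is less than $k$. So its order is at least $r(B)$, and submodularity
yields $\kappa(X_B\cap X_{B'})\le r(B')$. Thus $X_B\cap X_{B'}$ is a member of
$\CT$, it is disjoint from $B'$, and its order is $r(B')$. By minimality,
$X_{B'}\subseteq X_B$.

It remains to show that $H(B)=X_B$. If $v\notin X_B$, then $r(B+v)=r(B)$. If
$v\in X_B$, then either $B+v$ is spanning, or $X_{B+v}$ is a proper subset of
$X_B$, and then its order exceeds $r(B)$ by the choice of $X_B$. In both cases
$v\in H(B)$.
\end{proof}

\subsection{Witnesses}\label{sec:witness}

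A \emph{witness of order $k$} is a family $\CW\subseteq2^U$ such that
\begin{enumerate}[label=(W\arabic*),leftmargin=*]
\item\label{w1} if $X_1\cup X_2\cup X_3=U$, then some $X_i$ contains a member
  of $\CW$;
\item\label{w2} if $\kappa(X)<k$, then $X$ and $\bar X$ do not both contain a
  member of $\CW$;
\item\label{w3} no singleton of order less than $k$ contains a member of $\CW$.
\end{enumerate}
Let $\CT(\CW)$ consist of all sets of order less than $k$ that contain a member
of $\CW$. We say that $\CW$ is a witness \emph{for} $\CT(\CW)$.

\begin{lemma}\label{lem:witness}
If $\CW$ is a witness of order $k$, then $\CT(\CW)$ is a tangle of order $k$.
Given witnesses for tangles $\CT,\CT'$, in time polynomial in $n$ and the sizes
of the witnesses we can evaluate $r_\CT$, and we can compute $Z(\CT,\CT')$ or
report that there is no $(\CT,\CT')$-separation.
\end{lemma}

\begin{proof}
Axiom \ref{t1} follows from \ref{w1} for the sets $X,\bar X,\bar X$, and
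\ref{t3} is \ref{w3}. If three members of $\CT(\CW)$ had no common element,
their complements would cover $U$, and \ref{w1} would contradict \ref{w2}.

Let $\CW,\CW'$ be witnesses of orders $k,k'$ for $\CT,\CT'$. Then $r_\CT(B)$ is
the minimum of $k$ and the numbers $\kmin(W,B)$ for $W\in\CW$ disjoint from
$B$. The $(\CT,\CT')$-separations are exactly the $(W,W')$-separations of order
less than $\min\{k,k'\}$, for disjoint $W\in\CW$ and $W'\in\CW'$. So we compute
the leftmost minimum $(W,W')$-separation for every such pair. If the least
order that occurs is less than $\min\{k,k'\}$, then $Z(\CT,\CT')$ is the
smallest of the computed sets of this order. Otherwise there is no
$(\CT,\CT')$-separation.
\end{proof}

Witnesses are produced by the following procedure $\Split(\rho,Y,c)$, where
$\rho\colon2^U\to\{0,\dots,k\}$ is an arbitrary function, $Y\subseteq U$, and
$c\in\{2,3\}$. It builds a tree whose nodes are tuples $(B_1,\dots,B_c)$ of
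subsets of $Y$, starting from $(\emptyset,\dots,\emptyset)$. If $\rho(B_i)=k$
for some $i$, then the node is a leaf, and one such $B_i$ is \emph{recorded}.
Otherwise we look for a $v\in Y$ with $\rho(B_i+v)>\rho(B_i)$ for all
$i\in[c]$. If there is none, the whole procedure \emph{fails}. If there is one,
the node gets $c$ children, and the $i$th child arises by adding $v$ to $B_i$.

The tree has depth at most $ck$, because $\sum_i\rho(B_i)$ increases along
every edge. Suppose that the procedure does not fail and that
$Y\subseteq X_1\cup\dots\cup X_c$. We can walk down from the root, always
moving to a child $i$ with $v\in X_i$. This preserves $B_i\subseteq X_i$ for
all $i$, so some $X_i$ contains a recorded set.

\begin{lemma}\label{lem:certify}
There is a single-exponential algorithm that, given $k\le\ell$ and an oracle
for an arbitrary function $\rho\colon2^U\to\{0,\dots,k\}$, either fails or
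returns a witness of order $k$ with at most $27^k$ members. If $\rho=r_\CT$ for
a tangle $\CT$ of order $k$, then it returns a witness for $\CT$.
\end{lemma}

\begin{proof}
We run $\Split(\rho,U,3)$. If it succeeds, the family $\CW$ of recorded sets
satisfies \ref{w1}. We test \ref{w2} by computing $\kmin(W,W')$ for all
disjoint $W,W'\in\CW$, and \ref{w3} by inspection. If both hold, we return
$\CW$, and otherwise we fail.

Let $\rho=r_\CT$. At a node that is not a leaf,
$H(B_1)\cap H(B_2)\cap H(B_3)\neq\emptyset$ by Lemma~\ref{lem:H} and \ref{t2},
so $\Split$ succeeds. All recorded sets are spanning. Hence if $\kappa(X)<k$
and $X$ contains one of them, then $\bar X\notin\CT$ and so $X\in\CT$. This
gives \ref{w2}, \ref{w3} and $\CT(\CW)\subseteq\CT$. Equality follows from
\ref{t1} and \ref{t2}.
\end{proof}

\begin{remark}\label{rem:member}
If we keep the tree along with the witness, then membership in $\CT(\CW)$ can
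be decided by one oracle call and a walk of at most $3k$ steps. Indeed, given
$X$ with $\kappa(X)<k$, we walk down the tree for the cover
$X,\bar X,\emptyset$ and find a recorded set inside $X$ or inside $\bar X$. By
\ref{w2}, this tells us which of the two belongs to the tangle.
\end{remark}

Borrowing a term from matroid theory, we call a set $Y$ \emph{round} for a
tangle $\CT$ if it is not the union of two non-spanning sets. Round sets are
spanning, and supersets of round sets are round.

\begin{lemma}\label{lem:round}
Every member of every extension of $\CT$ is round for $\CT$. Given an oracle
for $r_\CT$, roundness can be tested in single-exponential time.
\end{lemma}

\begin{proof}
If $Y$ is the union of two non-spanning sets, then there are $X_1,X_2\in\CT$
with $Y\cap X_1\cap X_2=\emptyset$. So no extension of $\CT$ contains $Y$. For
the test, run $\Split(r_\CT,Y,2)$. If it succeeds, then $Y$ is round. If it
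fails at $(B_1,B_2)$, then $Y$ is the union of $Y\setminus H(B_1)$ and
$Y\setminus H(B_2)$, and these sets are not spanning by Lemma~\ref{lem:H}.
\end{proof}

\section{Flows and Routable Sequences}\label{sec:flows}

This section contains the two lemmas that drive our search. Tangles do not
occur in them. We fix an integer $k$ with $0\le k<\ell$.

For $x\in\ZZ^U$, let $x(X)=\sum_{v\in X}x(v)$, and let $e_v$ be the unit vector
at $v\in U$. A \emph{flow} is a vector $x\in\ZZ^U$ with $x(U)=0$ and
$x(X)\le\kappa(X)$ for all $X\subseteq U$. If $\kappa$ counts the edges of a
cut in a graph, then $x(v)$ is the net outflow at $v$ of an ordinary flow with
unit capacities. By Fact~\ref{fact:sfm} applied to $\kappa-x$, we can test in
polynomial time whether a vector is a flow, and find a violated inequality if
there is one.

A set $X$ is \emph{tight} for $x$ if $x(X)=\kappa(X)$. We will use the
following observation for several functions: if a submodular function is
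nonnegative on all sets between two given sets, then its zeros in this range
are closed under union and intersection. In particular, this holds for the
tight sets of any vector $x$ with $x(X)\le\kappa(X)$ for all $X$.

\subsection{Pushing Flow out of an Unknown Set}

Let $D=(d_1,\dots,d_p)$ be a sequence of elements of $U$, possibly empty and
possibly with repetitions. For $I\subseteq[p]$ we put
$\chi_D(I)=\sum_{i\in I}e_{d_i}$, and we abbreviate $\chi_D([p])$ by $\chi_D$.

For integers $q,t\ge1$, let $\Pi(q,t)$ be the set of all pairs $(I,J)$ of the
following form. The set $I$ is the intersection of $[q]$ with a union of
residue classes modulo $3t$, it satisfies $|I|\le q/2$, and $J$ consists of the
$|I|$ smallest numbers in $[q]\setminus I$. Thus $|\Pi(q,t)|\le8^t$. We call
$D$ \emph{routable} for a flow $x$ if
\[
x+\chi_D(I)-\chi_D(J)\quad\text{is a flow for all $q\in[p]$, $t\in[k+1]$ and
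$(I,J)\in\Pi(q,t)$.}
\]
Suppose that an unknown set $A$ of order at most $k$ contains an entry of a
routable sequence. The next lemma shows that we either know an element of $A$,
or can push $t\ge1$ further units out of $A$ by choosing among $2\cdot8^t$
options.

\begin{lemma}\label{lem:push}
Let $D=(d_1,\dots,d_p)$ be routable for a flow $x$, and let $A\subseteq U$
satisfy $\kappa(A)\le k$ and $x(A)\ge0$. Suppose that
$E=\{i\in[p]\mid d_i\in A\}$ is nonempty and $1\notin E$. Then there are
$t\in[k]$, $q\in\{2t,p\}\cap[p]$ and $(I,J)\in\Pi(q,t)$ with $|I\cap E|=t$ and
$J\cap E=\emptyset$.
\end{lemma}

\begin{proof}
Let $s=|E|$. For $t\in[s]$, let $q_t$ be the largest $q\le p$ with
$|E\cap[q]|=t$. Then $2\le q_1<q_2<\dots<q_s=p$. Call $t\in[s]$ \emph{good} if
$q_t\ge2t$. In particular, $1$ is good.

Let $t$ be good, and let $I$ consist of the numbers in $[q_t]$ that are
congruent modulo $3t$ to an element of $E\cap[q_t]$. If $q_t\le3t$, then
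$|I|=t\le q_t/2$. Otherwise there is a $g\ge1$ such that every residue class
has $g$ or $g+1$ elements in $[q_t]$. Since $I$ uses at most $t$ of the $3t$
classes, $|I|\le t(g+1)\le2tg\le q_t-|I|$. So in both cases there is a pair
$(I,J)\in\Pi(q_t,t)$, and it satisfies $|I\cap E|=t$ and $J\cap E=\emptyset$.

If $k+1$ were good, then its pair would yield a flow with value
$x(A)+k+1>\kappa(A)$ on $A$, which is impossible. Hence the largest $t$ such
that $1,\dots,t$ are all good is at most $k$. If $t=s$, then $q_t=p$. Otherwise
$2t\le q_t<q_{t+1}\le2t+1$, and so $q_t=2t$.
\end{proof}

\subsection{Finding a Routable Sequence}

We cannot always find a routable sequence that meets the unknown set $A$. When
we miss $A$, we want to make the region in which we search for it much smaller.

Let $x$ be a flow and $Q\subseteq U$. A \emph{reduction} of $(x,Q)$ is a triple
$(y,Y,R)$, where $y$ is a flow with $y(v)\ge x(v)$ for all $v\in\bar Q$, the
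set $Y$ is tight for $y$, and $R\subseteq Q\setminus Y$. It \emph{captures} a
set $A\subseteq U$ if
\[
y(v)\ge x(v)\text{ for all }v\in A,\qquad A\not\subseteq Y,\qquad
A\cap Q\subseteq Y\cup R.
\]

\begin{lemma}\label{lem:reduce}
There is a single-exponential algorithm that, given a flow $x$ and a nonempty
set $Q\subseteq U$, computes a sequence $D$ of at most $2\ell n$ elements of
$Q$ and a list of at most $2\ell n+2$ reductions of $(x,Q)$ such that
\begin{enumerate}
\item $D$ is routable for $x$;
\item\label{red:size} $\sum|R|^3\le\frac56|Q|^3$, where the sum is over all
  listed reductions $(y,Y,R)$;
\item\label{red:capture} every set $A\subseteq U$ with $A\cap Q\neq\emptyset$
  contains an entry of $D$ or is captured by a listed reduction.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Q=\{v\}$, we return $D=(v)$ and no reductions. So let $|Q|\ge2$. We put
$\mu(X)=|X\cap Q|/|Q|$ and $f(X)=\kappa(X)-x(X)$. The function $f$ is
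submodular, and $f(\emptyset)=f(U)=0$. As $-x(X)=x(\bar X)\le\kappa(X)$, we
have $0\le f(X)\le2\ell n$ for all $X$.

The idea is to take a balanced set $S$, and to let $D$ consist of sinks that
suffice to make $S$, or a slightly larger set, tight. If $D$ is not routable,
we either discard a sink, or we find a set in which the sinks are too crowded.
Crowded sets are collected in a set $G$ that receives no further sinks. Once
$G$ is large, it is a balanced set with a smaller $f$-value than $S$.

Formally, the algorithm maintains sets $S,G\subseteq U$ and a vector
$z\in\NN^U$ such that
\begin{enumerate}[label=(\roman*)]
\item\label{inv1} $\frac16\le\mu(S)\le\frac23$ and $\mu(G)<\frac16$;
\item\label{inv2} $z$ vanishes outside $Q\setminus S$, and $z(\bar X)\le f(X)$
  for all $X\supseteq S$;
\item\label{inv3} $z(X)\le f(X)$ for all $X\subseteq G$, and $z(G)=f(G)$.
\end{enumerate}
Note that \ref{inv2} implies $z(U)=z(\bar S)\le f(S)\le2\ell n$. Initially, $S$
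consists of $\lfloor|Q|/2\rfloor$ elements of $Q$, and $G=\emptyset$ and $z=0$.
The algorithm works in rounds, each made up of the following steps.

\step{Step 1: Adding sinks.}
As long as there is a $v\in Q\setminus(S\cup G)$ such that $z+e_v$ satisfies
\ref{inv2}, we replace $z$ by $z+e_v$. This does not affect \ref{inv3}.

\step{Step 2: Discarding sinks.}
Let $D_0$ be a sequence with $\chi_{D_0}=z$. We construct subsequences
$D_1,D_2,\dots$ of it. Suppose that $D_{i-1}=(d_1,\dots,d_p)$ has been defined.
If it is routable for $x$, we put $h=i-1$ and $D=D_h$, and the current round is
the last one.

Otherwise, take a pair $(I,J)$ that violates routability, say
$I=\{a_1,\dots,a_m\}$ and $J=\{b_1,\dots,b_m\}$. We add the vectors
$e_{d_{a_j}}-e_{d_{b_j}}$ to $x$ for $j=1,2,\dots$ in turn. Let $g$ be the
first index at which the result is not a flow, let $Y$ be a set whose
inequality is then violated, and let
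\[
y=x+\sum_{j<g}\big(e_{d_{a_j}}-e_{d_{b_j}}\big)
\]
be the preceding flow. By integrality, $Y$ is tight for $y$, and we have
$d_{a_g}\in Y$ and $d_{b_g}\notin Y$. Consequently,
\begin{equation}\label{eq:crowded}
f(Y)=y(Y)-x(Y)\le\big|\{j<g\mid d_{a_j}\in Y\}\big|<z(Y).
\end{equation}
If $\mu(Y)\le\frac12$, we abandon Step~2 and go to Step~3 with this set $Y$. If
$\mu(Y)>\frac12$, we put $y_i=y$, $Y_i=Y$ and $v_i=d_{b_g}$, obtain $D_i$ from
$D_{i-1}$ by deleting the entry at position $b_g$, and continue with Step~2.
The positions $b_j$ for $j<g$ are not deleted, so
\begin{equation}\label{eq:record}
Y_i\text{ is tight for }y_i,\qquad v_i\notin Y_i,\qquad y_i\ge x-\chi_{D_i}.
\end{equation}

\step{Step 3: Enlarging $G$.}
Let $G^+=G\cup Y$. Starting from $0$ and adding unit vectors, we find a maximal
$z'\in\NN^U$ with $z'\le z$ and $z'(X)\le f(X)$ for all $X\subseteq G^+$. Let
$G'$ be the largest subset of $G^+$ with $z'(G')=f(G')$. If $\mu(G')<\frac16$,
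we start the next round with $(S,G',z')$ in place of $(S,G,z)$. Otherwise we
start it with $(G',\emptyset,0)$. Since
$\mu(G')\le\mu(G)+\mu(Y)<\frac23$, the invariants are preserved in both cases.

\claim{1}
In Step~3, we have $G\subsetneq G'$ and $f(G')<f(S)$.

\cproof
Let $\delta=z(U)-z'(U)$. By \eqref{eq:crowded}, $\delta>0$. Hence
$f(G')=z'(G')<z(U)\le f(S)$.

Consider the submodular function $\varphi=f-z$. For every $X\subseteq G^+$,
\[
\varphi(X)=\big(f(X)-z'(X)\big)-\big(z(X)-z'(X)\big)\ge-\delta,
\]
and equality implies $z'(X)=f(X)$ and thus $X\subseteq G'$. By the maximality
of $z'$, every $v$ with $z'(v)<z(v)$ lies in $G'$. Therefore
$\varphi(G')=-\delta$. By \ref{inv3}, $\varphi(G)=0$ and
$\varphi(G\cap G')\ge0$. Submodularity gives $\varphi(G\cup G')\le-\delta$, and
so $G\subseteq G'$. The sets differ because $\varphi(G)\neq\varphi(G')$.
\uend

So every round but the last either decreases $f(S)$, or keeps $S$ and enlarges
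$G$. There are at most $(2\ell n+1)(n+1)$ rounds. Each needs
$8^k(\ell n)^{O(1)}$ submodular minimisations, and hence the algorithm runs in
single-exponential time. From now on, all symbols refer to the last round.

\claim{2}
We can compute a flow $x^*\ge x-z$ and a set $S^*$ that is tight for $x^*$ and
satisfies $\frac16\le\mu(S^*)\le\frac56$.

\cproof
The function $X\mapsto f(X)-z(\bar X)$ is submodular, it is nonnegative on the
supersets of $S$, and it vanishes at $U$. Let $S^*$ be its smallest zero that
contains $S$. Since Step~1 has stopped, every $v\in Q\setminus(S\cup G)$ lies
outside some such zero. Thus $S^*\cap Q\subseteq S\cup G$, and the bounds on
$\mu(S^*)$ follow from \ref{inv1}.

Starting from $x-z$, we add unit vectors $e_v$ with $v\in S^*$ for as long as
the value on each set $X$ stays at most $\kappa(X)$. Let $x'$ be the result.
Each element of $S^*$ lies in a set that is tight for $x'$, so there is a tight
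set $X\supseteq S^*$. Using that $x'=x-z$ outside $S^*$, and then \ref{inv2},
we get
\begin{align*}
x'(S^*)&=\kappa(X)-x(X\setminus S^*)+z(X\setminus S^*)
=x(S^*)+f(X)+z(X\setminus S^*)\\
&\ge x(S^*)+z(\bar{S^*})=x(S^*)+f(S^*)=\kappa(S^*).
\end{align*}
So $S^*$ is tight for $x'$. We continue in the same way, now with arbitrary
$v\in U$, and call the result $x^*$. Then $S^*$ is still tight, and $U$ is a
union of tight sets, so $x^*(U)=\kappa(U)=0$. Altogether we have added $z(U)$
unit vectors.
\uend

The algorithm returns $D=D_h$ and the triples
\[
(x^*,\emptyset,Q\cap S^*),\qquad(x^*,S^*,Q\setminus S^*),\qquad
(y_i,Y_i,R_i)\quad\text{for }i\in[h],
\]
where $R_i=(Q\setminus Y_i)\cap Y_{i+1}\cap\dots\cap Y_h$. All these flows are
at least $x-z$, and $z$ vanishes outside $Q$, so the triples are reductions of
$(x,Q)$. Moreover, $h\le z(U)\le2\ell n$.

The sets $R_i$ are pairwise disjoint subsets of $Q$, each of size less than
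$|Q|/2$. Hence $\sum_i|R_i|^3\le\frac14|Q|^3$. The first two triples contribute
at most $\big((\frac16)^3+(\frac56)^3\big)|Q|^3=\frac7{12}|Q|^3$. This proves
\ref{red:size}.

To prove \ref{red:capture}, let $A$ be a nonempty set that contains no entry of
$D_h$. If it contains no entry of $D_0$ either, then $x^*\ge x$ on $A$. In this
case the first triple captures $A$ if $A\subseteq S^*$, and the second does if
$A\not\subseteq S^*$. Otherwise, let $i_0\ge1$ be least such that $A$ contains
no entry of $D_{i_0}$. Then $v_{i_0}\in A\setminus Y_{i_0}$. Let $i$ be the
largest index with $A\not\subseteq Y_i$. As $i\ge i_0$, \eqref{eq:record} shows
that $y_i\ge x$ on $A$. As $A\subseteq Y_j$ for all $j>i$, we have
$A\cap Q\subseteq Y_i\cup R_i$. So $(y_i,Y_i,R_i)$ captures $A$.
\end{proof}

\section{Constructing the Tangles}\label{sec:ds}

In Sections~\ref{sec:search} and~\ref{sec:extend}, $\CT$ is a tangle of order
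$k<\ell$, given by a witness with at most $27^k$ members. The symbols $r$ and
$H$ and the words ``spanning'' and ``round'' refer to $\CT$. By
Lemmas~\ref{lem:witness} and~\ref{lem:round}, all of these can be computed or
tested in single-exponential time. A \emph{successor} of $\CT$ is a tangle of
order $k+1$ that extends $\CT$.

\subsection{Searching for Members of an Unknown Tangle}\label{sec:search}

The following lemma is the core of the paper.

\begin{lemma}\label{lem:list}
In single-exponential time we can compute a family $\CK$ of spanning sets such
that every member of every successor of $\CT$ contains a member of $\CK$.
\end{lemma}

\begin{proof}
We build a search tree whose nodes are tuples $(x,X,Q,K,j)$. Here $x$ is a
flow, $X$ is tight for $x$, the set $Q\subseteq\bar X$ is nonempty,
$K\subseteq U$, and $0\le j\le k$. Intuitively, $K$ is the part of the unknown
member that we have found, $Q$ is where we look for more, and $j$ is the amount
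of flow that we have pushed out of it. The root is
$(0,\emptyset,U,\emptyset,0)$.

If $K$ is spanning, then the node is a leaf, and we put $K$ into $\CK$.
Otherwise let $Q'=Q\cap H(K)$. If $Q'$ is empty, the node is a leaf. If not, we
apply Lemma~\ref{lem:reduce} to $(x,Q')$ and obtain a routable sequence
$D=(d_1,\dots,d_p)$ and a list of reductions. The children of the node are
\begin{enumerate}[label=(\alph*)]
\item\label{ch:a} $(y,\,X\cup Y,\,R,\,K,\,j)$, for every listed reduction
  $(y,Y,R)$ with $R\neq\emptyset$;
\item\label{ch:b} $(x,\,X,\,Q',\,K+d_1,\,j)$, if $p\ge1$;
\item\label{ch:c} $(x+\chi_D(I)-\chi_D(J),\,X,\,Q',\,K,\,j+t)$, for all
  $t\in[k-j]$, $q\in\{2t,p\}\cap[p]$ and $(I,J)\in\Pi(q,t)$.
\end{enumerate}
These tuples have the required form. Indeed, each new vector is a flow and is
at least $x$ on $X$, because $X\cap Q'=\emptyset$. So $X$ stays tight, and in
\ref{ch:a} the union $X\cup Y$ is tight as well.

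\claim{1}
The tree has at most $40\cdot2^{14k}n^3$ nodes.

\cproof
Give the node $(x,X,Q,K,j)$ the weight $|Q|^3\cdot128^{2k-j-r(K)}$, which is at
least $1$. In \ref{ch:b} the rank increases, because $d_1\in H(K)$. So by
Lemma~\ref{lem:reduce}\ref{red:size}, the total weight of the children of a
node is at most its own weight times
\[
\frac56+\frac1{128}+\sum_{t\ge1}\frac{2\cdot8^t}{128^t}
=\frac56+\frac1{128}+\frac2{15}<\frac{39}{40}.
\]
The root has weight at most $2^{14k}n^3$. Summing over the levels of the tree
proves the claim.
\uend

Thus $\CK$ is computed in single-exponential time. Now let $\CT'$ be a
successor of $\CT$ and $A\in\CT'$. To show that $A$ contains a member of $\CK$,
we may assume that $A$ is inclusion-wise minimal in $\CT'$. Note that
$\kappa(A)\le k$.

\claim{2}
Let $x$ be a flow that is nonnegative on $A$, and let $X$ be tight for $x$ with
$A\not\subseteq X$. Then $\bar{A\cap X}\in\CT'$.

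\cproof
We have $\kappa(A\cup X)\ge x(A\cup X)\ge x(X)=\kappa(X)$. So
$\kappa(A\cap X)\le\kappa(A)\le k$ by submodularity. The proper subset
$A\cap X$ of $A$ is not in $\CT'$, and hence its complement is.
\uend

Call a node $(x,X,Q,K,j)$ \emph{faithful} if $x$ is nonnegative on $A$,
\[
x(A)\ge j,\qquad K\subseteq A,\qquad A\not\subseteq X,
\]
and either $K$ is spanning or $A\cap H(K)\subseteq X\cup Q$. The root is
faithful. Consider a faithful node at which $K$ is not spanning. The sets $A$,
$\bar{A\cap X}$ and $H(K)$ belong to $\CT'$ by Claim~2 and Lemma~\ref{lem:H}.
By \ref{t2} they have a common element, and this element lies in $Q$. Therefore
\begin{equation}\label{eq:nonempty}
A\cap Q\cap H(K)\neq\emptyset .
\end{equation}

\claim{3}
Every faithful node at which $K$ is not spanning has a faithful child.

\cproof
By \eqref{eq:nonempty}, $A$ meets $Q'$, and by faithfulness,
$A\cap H(K)\subseteq X\cup Q'$. By Lemma~\ref{lem:reduce}\ref{red:capture}, one
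of the following cases occurs.

\step{Case 1: A listed reduction $(y,Y,R)$ captures $A$.}
Then $y\ge x$ on $A$. Claim~2, applied to $(x,X)$ and to $(y,Y)$, shows that
$\bar{A\cap X}$ and $\bar{A\cap Y}$ belong to $\CT'$. So
$A\not\subseteq X\cup Y$ by \ref{t2}. Furthermore,
$A\cap H(K)\subseteq X\cup(A\cap Q')\subseteq X\cup Y\cup R$. Thus the tuple in
\ref{ch:a} meets all conditions of faithfulness. The argument for
\eqref{eq:nonempty} applies to it and shows that $R\neq\emptyset$, so it is a
child.

\step{Case 2: $p\ge1$ and $d_1\in A$.}
The child in \ref{ch:b} is faithful, because either $K+d_1$ is spanning, or
$H(K+d_1)\subseteq H(K)$ by Lemma~\ref{lem:H}.

\step{Case 3: $A$ contains an entry of $D$, but $d_1\notin A$.}
Take $t,q,I,J$ from Lemma~\ref{lem:push}. The flow
$x'=x+\chi_D(I)-\chi_D(J)$ satisfies $x'\ge x$ on $A$, and
$j+t\le x(A)+t=x'(A)\le\kappa(A)\le k$. So the corresponding tuple in
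\ref{ch:c} is a child, and it is faithful.
\uend

Since the tree is finite, there is a faithful node at which $K$ is spanning.
For this node we have $K\in\CK$ and $K\subseteq A$.
\end{proof}

\begin{corollary}\label{cor:minimal}
Given a spanning set $B$, we can compute in single-exponential time a family
$\CA(B)$ of sets of order $k$, all disjoint from $B$, with the following
property. If $\CT'$ is a successor of $\CT$ and $A$ is an inclusion-wise
minimal member of $\CT'$ with $A\cap B=\emptyset$, then $A\in\CA(B)$.
\end{corollary}

\begin{proof}
For all $K\in\CK$ and $v\in U$ with $(K+v)\cap B=\emptyset$, we compute the
leftmost minimum $(K+v,B)$-separation $A_{K,v}$. We put it into $\CA(B)$ if its
order is $k$.

Let $\CT'$ and $A$ be as in the statement, and choose $K\in\CK$ with
$K\subseteq A$. By \eqref{eq:span}, $\kmin(K,B)=\kappa(A)=k$. So for every
$v\in A$, the set $A_{K,v}$ has order $k$ and satisfies
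$v\in A_{K,v}\subseteq A$. All these sets, and hence all nonempty unions of
them, are minimum $(K,B)$-separations. If $\CT'$ contained the complement of
$A_{K,v}$ for every $v\in A$, then repeated use of \eqref{eq:up} would give
$\bar A\in\CT'$, which is false. So some $A_{K,v}$ with $v\in A$ belongs to
$\CT'$, and it equals $A$ by minimality.
\end{proof}

\subsection{From One Order to the Next}\label{sec:extend}

Corollary~\ref{cor:minimal} lets us turn a membership test for a successor into
a rank oracle, and hence into a witness. It also provides a short list of
candidates for the membership test. Wrong candidates do no harm, since
Lemma~\ref{lem:certify} never returns anything but a witness.

\begin{lemma}\label{lem:extend}
In single-exponential time we can compute a list of witnesses of order $k+1$,
each with at most $27^{k+1}$ members, that includes a witness for every
successor of $\CT$.
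\end{lemma}

\begin{proof}
Let $O$ be any procedure that accepts or rejects sets of order $k$. Define
\[
\rho_O(B)=
\begin{cases}
r(B)&\text{if $B$ is not spanning,}\\
k&\text{if $B$ is spanning and $O$ accepts some member of $\CA(B)$,}\\
k+1&\text{otherwise.}
\end{cases}
\]
Suppose that $O$ decides membership in a successor $\CT'$. Then
$\rho_O=r_{\CT'}$. For non-spanning $B$, this holds because $\CT$ is the
truncation of $\CT'$. For spanning $B$ we have $r_{\CT'}(B)\ge k$, with
equality if and only if some member of $\CT'$, and hence some minimal member,
is disjoint from $B$. By Corollary~\ref{cor:minimal}, this happens if and only
if $\CA(B)\cap\CT'\neq\emptyset$.

To \emph{try} $O$ means to run the algorithm of Lemma~\ref{lem:certify} with
order $k+1$ on $\rho_O$, and to add the result to our list if it does not fail.

We first try the following procedure. On input $X$, it rejects if $X$ is not
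round. Otherwise it accepts if $\bar X$ is not round. If both sets are round,
it interrupts the whole trial. By Lemma~\ref{lem:round}, each answer that it
gives is correct for every successor of $\CT$. So if there is no interruption,
then for every successor $\CT'$ the trial proceeds exactly as it would with a
membership test for $\CT'$. It thus returns a witness for $\CT'$, and we are
done.

If the trial is interrupted, we have a set $Y$ such that $\kappa(Y)=k$ and both
$Y$ and $\bar Y$ are round. For every $A\in\CA(Y)\cup\CA(\bar Y)$ we then try
the following procedure $O_A$. If $\bar{A\cup X}$ is spanning, it accepts $X$
if and only if $A\subseteq X$. Otherwise it accepts $X$ if and only if
$A\cap X\neq\emptyset$.

\claim{1}
For every successor $\CT'$, one of the procedures $O_A$ decides membership in
$\CT'$.

\cproof
By symmetry we may assume that $Y\in\CT'$. Let $A\subseteq Y$ be an
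inclusion-wise minimal member of $\CT'$. Then $A\in\CA(\bar Y)$. The set $A$ is
spanning by Lemma~\ref{lem:round}, and $\bar A\supseteq\bar Y$ is round. Let
$X$ have order $k$.

Suppose that $\bar{A\cup X}$ is spanning. Then
$\kappa(A\cup X)\ge k=\kappa(A)$ by \eqref{eq:span}, and so
$\kappa(A\cap X)\le k$ by submodularity. If $X\in\CT'$, then $A\cap X\in\CT'$
by \eqref{eq:up}, and $A\subseteq X$ by minimality. Conversely, $A\subseteq X$
implies $X\in\CT'$.

If $\bar{A\cup X}=\bar A\cap\bar X$ is not spanning, then $\bar A\cap X$ is,
because $\bar A$ is round. The preceding argument, applied to $\bar X$, shows
that $\bar X\in\CT'$ if and only if $A\subseteq\bar X$. That is, $X\in\CT'$ if
and only if $A\cap X\neq\emptyset$.
\uend

So the list includes a witness for every successor. The number of trials, the
number of evaluations of $\rho_O$ per trial, the number of calls to $O$ per
evaluation, and the time per call are all single-exponential, and so is their
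product.
\end{proof}

\subsection{The Data Structure}

A \emph{comprehensive tangle data structure} of order $\ell$, as defined
in~\cite{gs16}, numbers the tangles of order at most $\ell$ as
$\CT_1,\CT_2,\dots$ and supports the following operations.
\begin{enumerate}
\item\label{op:count} Report $\ell$, the number of tangles of order at most a
  given $j\le\ell$, or the order of a given $\CT_i$.
\item\label{op:member} Given $i$ and $X$, decide whether $X\in\CT_i$.
\item\label{op:trunc} Return the index of the truncation of $\CT_i$ to a given
  order.
\item\label{op:sep} Return $Z(\CT_i,\CT_{i'})$, or report that there is no
  $(\CT_i,\CT_{i'})$-separation.
\item\label{op:find} Given $j\le\ell$ and a membership oracle for a tangle of
  order $j$, return its index.
\end{enumerate}

\begin{theorem}\label{theo:ds}
There is a deterministic algorithm that, given $\ell$ and oracle access to a
connectivity function on $n$ elements, computes a comprehensive tangle data
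structure of order $\ell$ in time $2^{O(\ell)}n^{O(1)}$. Each operation of the
data structure takes time $(\ell n)^{O(1)}$.
\end{theorem}

\begin{proof}
For $k=0,\dots,\ell$ we compute one witness with at most $27^k$ members for
each tangle of order $k$. The only tangle of order $0$ is empty and has the
witness $\{\emptyset\}$. To pass from $k$ to $k+1$, we apply
Lemma~\ref{lem:extend} to each tangle of order $k$. There are at most $n$ of
these by Fact~\ref{fact:rs}. Every tangle of order $k+1$ is a successor of its
truncation, so we obtain a witness for it, and every witness that we obtain
defines a tangle. We remove duplicates by Lemma~\ref{lem:witness}. A witness is
an explicit family of sets that can be used without reference to lower orders.
Hence the running times of the $\ell$ stages add up, and the total is
single-exponential.

Next, we use Lemma~\ref{lem:witness} to tabulate the answers to \ref{op:sep}.
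This also settles \ref{op:trunc}, since the truncation of $\CT_i$ to order $j$
is the only tangle of order $j$ that is not separated from $\CT_i$. The numbers
in \ref{op:count} are stored. For \ref{op:member} we keep the trees of
Remark~\ref{rem:member}. For \ref{op:find} we return the unique index $i$ of a
tangle of order $j$ such that the given tangle contains $Z(\CT_i,\CT_{i'})$ for
all other tangles $\CT_{i'}$ of order $j$.
\end{proof}

\section{Tree Decompositions and Branch Decompositions}

We now derive the two decomposition algorithms. Both work with contractions.
Given pairwise disjoint nonempty subsets of $U$, we \emph{contract} them by
replacing each with a single new element. A subset of the new ground set has an
obvious \emph{expansion} to a subset of $U$, and its order is defined to be the
order of this expansion. The result is a connectivity function on at most $n$
elements.

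For a node $t$ of a tree decomposition $(T,\beta)$, let $\kappa\contract_t$ be
obtained by contracting the sets $\tilde\beta(t,s)$ for all neighbours $s$ of
$t$. For a tangle $\CT$, let $\CT\contract_t$ consist of the sets whose
expansions belong to $\CT$. We rely on the following construction.

\begin{fact}[{Grohe and Schweitzer \cite[Lemmas 4.2, 4.5, 4.8 and the proof of
Theorem 4.12]{gs16}}]\label{fact:construction}
Start with the one-node decomposition for $k=0$, and pass from a decomposition
$(T,\beta,\tau)$ for the tangles of order at most $k$ to the next one as
follows.
\begin{enumerate}
\item\label{gs1} For every node $t$ in the image of $\tau$, consider the
  tangles $\CT$ of order $k+1$ that extend $\tau^{-1}(t)$. The families
  $\CT\contract_t$ are distinct tangles of $\kappa\contract_t$ of order $k+1$.
\item\label{gs2} While at least two of these tangles of $\kappa\contract_t$
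  remain, select all inclusion-wise minimal sets among the separations
  $Z(\CT_1,\CT_2)$ of remaining tangles, and remove every $\CT_1$ for which some
  $Z(\CT_1,\CT_2)$ has been selected.
\item\label{gs3} Form the family consisting of the sets $\tilde\beta(s,t)$, the
  expansions of all selected sets, and their complements. From this family, a
  polynomial time algorithm computes a tree decomposition $(T',\beta')$ whose
  sets $\tilde\beta'(s,t)$ are exactly the members of the family.
\item\label{gs4} For every maximal tangle $\CT$ of order at most $k+1$, let
  $\tau'(\CT)$ be the unique node $t$ with $\tilde\beta'(s,t)\in\CT$ for all
  neighbours $s$ of $t$.
\end{enumerate}
Then $(T',\beta',\tau')$ is a tree decomposition for the tangles of order at
most $k+1$, and the construction is canonical.
\end{fact}

\begin{theorem}\label{theo:candec}
There is a deterministic algorithm that, given $\ell$ and oracle access to a
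connectivity function on $n$ elements, computes a canonical tree decomposition
for the tangles of order at most $\ell$ in time $2^{O(\ell)}n^{O(1)}$.
\end{theorem}

\begin{proof}
We build the data structure of Theorem~\ref{theo:ds} for $\kappa$ and carry out
Fact~\ref{fact:construction} for $k=0,\dots,\ell-1$. By Fact~\ref{fact:rs},
there are at most $\ell n+1$ tangles to consider, and hence polynomially many
nodes $t$ in step~\ref{gs1}.

For each of them, the extensions of $\tau^{-1}(t)$ are found by truncation
queries. The sets contracted in $\kappa\contract_t$ are members of tangles by
\ref{td2}, so they are nonempty. We apply Theorem~\ref{theo:ds} to
$\kappa\contract_t$. A membership query for $\CT\contract_t$ is a membership
query for $\CT$, so operation~\ref{op:find} gives us the index of
$\CT\contract_t$ in the new data structure. Step~\ref{gs2} then has at most $n$
iterations, and each of them compares $O(n^2)$ tabulated sets.
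Step~\ref{gs3} takes polynomial time, and step~\ref{gs4} needs polynomially
many membership queries. In total, we apply Theorem~\ref{theo:ds} polynomially
often and do a polynomial amount of further work.
\end{proof}

The numbering of the tangles and their witnesses depend on arbitrary choices.
The decomposition does not, as Fact~\ref{fact:construction} only refers to the
tangles themselves.

For branch decompositions, we combine Theorem~\ref{theo:ds} with the reduction
from construction to decision that is used in~\cite{os07}.

\begin{theorem}\label{theo:bw}
There is a deterministic algorithm that, given $k$ and oracle access to a
connectivity function on $n\ge2$ elements, finds a branch decomposition of
width at most $k$ or reports that there is none, in time $2^{O(k)}n^{O(1)}$.
\end{theorem}

\begin{proof}
By Fact~\ref{fact:rs}, Theorem~\ref{theo:ds} with $\ell=k+1$ decides whether
the branch width is at most $k$. Suppose that it is. Then all singletons have
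order at most $k$. If $n=2$, there is only one branch decomposition. If
$n\ge3$, then a decomposition of width at most $k$ has two leaves $u,v$ with a
common neighbour, and contracting $\{u,v\}$ gives a function of branch width at
most $k$. We find a pair with the latter property by testing all pairs, and we
decompose the contracted function recursively. Attaching $u$ and $v$ to the
leaf of the new element yields a branch decomposition of $\kappa$ of width at
most $k$. Altogether we use $O(n^3)$ tests.
\end{proof}

The rank width, carving width and branch width of a graph are the branch widths
of connectivity functions that can be evaluated in polynomial time
(see~\cite{os06,os07}). The same holds for the branch width of a matroid given
by a rank oracle. So Theorem~\ref{theo:bw} applies to all of them.

\section{A Lower Bound}

We finally show that the dependence on the order cannot be subexponential. The
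proof hides a circuit-hyperplane in a uniform matroid, which is a standard way
of obtaining oracle lower bounds (see~\cite{jk82}).

\begin{theorem}\label{theo:lower}
Let $k\ge3$ and $n=3k-2$. Consider an algorithm, possibly randomised with error
probability at most $1/3$, that solves one of the following problems for
connectivity functions on $n$ elements:
\begin{enumerate}
\item\label{lb1} decide whether there is a tangle of order $k$, or
  equivalently, whether the branch width is at least $k$;
\item\label{lb2} compute the tree $T$ of a tree decomposition for the tangles
  of order at most $k$.
\end{enumerate}
Then it makes at least $\frac13\binom{2k-1}{k}=2^{\Omega(k)}$ oracle queries in
the worst case.
\end{theorem}

\begin{proof}
Fix $P\subseteq U$ with $|P|=k-1$, and let $C$ range over the
$\binom{2k-1}{k}$ subsets of $\bar P$ of size $k$. Let
$\lambda(X)=\min\{|X|,|\bar X|,k\}$. Let $\lambda_C$ agree with $\lambda$,
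except that $\lambda_C(C)=\lambda_C(\bar C)=k-1$. These are the connectivity
functions of two matroids of rank $k$, namely the uniform matroid and the
matroid whose bases are all $k$-sets other than $C$. Let $\sigma(X)=k$ if both
$X$ and $\bar X$ meet $P$, and $\sigma(X)=0$ otherwise. This is a connectivity
function too.

\claim{1}
The function $\lambda$ has a tangle of order $k$, and $\lambda_C$ has none.

\cproof
As $3(k-1)<n$, the sets $X$ with $|\bar X|\le k-1$ form a tangle of order $k$
of $\lambda$. Suppose that $\lambda_C$ has a tangle of order $k$. By \ref{t3},
\eqref{eq:up} and induction on the size, it contains the complement of every
set of at most $k-1$ elements. By \eqref{eq:up} it then contains $\bar C$. But
$\bar C$ is the union of two sets of size $k-1$, which contradicts \ref{t2}.
\uend

\claim{2}
For $\lambda+\sigma$ the tree in \ref{lb2} has an edge, and for
$\lambda_C+\sigma$ it has none.

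\cproof
For $\lambda+\sigma$, the sets of order less than $k$ that contain $P$ form a
tangle of order $k$. So do the sets $X$ of order less than $k$ with
$|\bar X|\le k-1$. The set $P$ separates these two tangles, so there is an edge
by \ref{td1}.

Now let $\CT$ be a tangle of $\lambda_C+\sigma$ of order at most $k$. Each of
its members contains $P$ or is disjoint from $P$. Suppose that some member $X$
is disjoint from $P$, and choose it minimal. Since its order is less than $k$,
we have $2\le|X|\le k-1$, or $X=C$, or $X=\bar P$. In each case $X$ is the
union of two proper subsets whose orders are at most that of $X$. In the first
two cases we split off one element, and in the last we take $C$ and
$\bar P\setminus C$. By minimality, the complements of both subsets lie in
$\CT$, and this contradicts \ref{t2}. So all members of all these tangles
contain $P$, and no two of the tangles can be separated. By \ref{td2}, there is
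no edge.
\uend

Thus the algorithm has to distinguish $\lambda$ from every $\lambda_C$, or
$\lambda+\sigma$ from every $\lambda_C+\sigma$. The two functions of such a
pair differ only at $C$ and $\bar C$. So on input $\lambda$ or
$\lambda+\sigma$, respectively, the algorithm queries $C$ or $\bar C$ with
probability at least $1/3$, for each $C$. Since $|\bar C|\neq k$, a query
counts for at most one $C$. The expected number of queries is therefore at
least $\frac13\binom{2k-1}{k}$.
\end{proof}

\section{Conclusions}

We have shown that the tangles of order at most $k$, their canonical tree
decomposition, and branch decompositions of width at most $k$ can all be
computed in time $2^{O(k)}n^{O(1)}$. In the oracle model this is optimal up to
the two hidden constants.

We have made no attempt to keep these constants small, and our polynomial
factor is larger than that of Korhonen and Oum~\cite{ko26}. For concrete
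functions, the submodular minimisations can be replaced by maximum flow or
matroid intersection computations. It would be interesting to know whether a
single-exponential dependence on $k$ is compatible with an almost linear
dependence on the size of a graph.

The canonical decomposition was originally made algorithmic with a view to
isomorphism testing for graphs of bounded rank width~\cite{gs15}.
Theorem~\ref{theo:candec} shows that computing it is no obstacle to a
fixed-parameter algorithm for that problem. The treatment of the individual
parts of the decomposition is a separate matter, which our results do not
address.

\end{document}
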